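\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Rel}{Rel}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\sys}{sys}
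\DeclareMathOperator{\supp}{supp}

\title{Polynomial mixing of real Rel flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that real Rel flows mix at a polynomial rate on each component of each stratum of area-$1$ holomorphic $1$-forms with more than one zero. As a consequence, the forms whose orbit fails to be dense, or fails to equidistribute, have positive Hausdorff codimension. The same holds in an arbitrary $\SL(2,\R)$-orbit closure, for every Rel direction along which the Hodge structure on the tangent space varies. In orbit closures that are defined over $\Q$ or have complex dimension $3$, a single dense orbit implies polynomial mixing.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\kappa$ be a partition of $2g-2$ into $n>1$ positive parts. Let $\wt\Omega_1\cM_g(\kappa)$ be the space of area-$1$ holomorphic $1$-forms of genus $g$ whose zeros are labelled and have orders $\kappa$. A vector $v$ in $\R^n_0=\R^n/\R(1,\dots,1)$ gives a partially defined map $\Rel_v$ of this space, which slides the $i$th zero horizontally by $v_i$ and keeps all absolute periods fixed. The maps $\Rel_{tv}$, $t\in\R$, form a \emph{real Rel flow}. This flow is defined almost everywhere and preserves the Masur--Veech measure.

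Winsor \cite{Win1} proved that each nontrivial real Rel flow has a dense orbit in each component of $\wt\Omega_1\cM_g(\kappa)$. Chaika and Weiss \cite{CW} then deduced that these flows are mixing from a measure classification on products of strata announced by Brown, Eskin, Filip and Rodriguez Hertz. Neither argument gives a rate. The purpose of this paper is to obtain one.

\medskip\noindent\textbf{Main results.}
Put $|v|=\max_{i,j}|v_i-v_j|$. Let $\|f\|_{\Lip}$ be the sum of $\sup|f|$ and the Lipschitz constant of $f$ for the Finsler metric of \cite{AGY}. This norm is finite on $C^1_c$.

\begin{thm}\label{thm:strata}
Let $\cC$ be a connected component of $\wt\Omega_1\cM_g(\kappa)$, where $n>1$, and let $\mu$ be its Masur--Veech probability measure. There are $C,\delta>0$ such that for all nonzero $v\in\R^n_0$ and all bounded Lipschitz functions $f_1,f_2$ on $\cC$,
\begin{equation}\label{eq:mix}
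\left|\int (f_1\circ\Rel_v)\,f_2\,d\mu-\int f_1\,d\mu\int f_2\,d\mu\right|
\le C|v|^{-\delta}\|f_1\|_{\Lip}\|f_2\|_{\Lip}.
\end{equation}
\end{thm}

The proof does not use measure classification on products of strata. A power law is the correct form of the bound, since \eqref{eq:mix} fails for large $\delta$ (Section \ref{sec:dim}). The rate also gives information on individual orbits that ergodicity does not.

\begin{cor}\label{cor:dim}
There is $\delta'>0$, depending only on $\cC$, with the following property. For each nonzero $v\in\R^n_0$ and each $x\in\cC$ outside a set of Hausdorff dimension at most $\dim\cC-\delta'$, the orbit $\Rel_{\R v}x$ is defined for all time and both of its halves equidistribute with respect to $\mu$. In particular, this orbit is dense.
\end{cor}

Now let $\cM\subset\wt\Omega_1\cM_g(\kappa)$ be any $\SL(2,\R)$-orbit closure, with its affine probability measure $\mu$. The cone over $\cM$ is modelled on $T\otimes\C$, where $T$ is a flat bundle of real relative cohomology classes. We call $\dim T$ the complex dimension of $\cM$. Let $p$ be the projection to absolute cohomology. Then $\cR=T\cap\ker p\subset\R^n_0$ is the space of real Rel directions tangent to $\cM$.

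We call $v\in\cR$ \emph{isotrivial} if the Hodge norm on $p(T)$ is parallel along all the local curves $z\mapsto\Rel_{zv}x$, where $z\in\C$ and $x\in\cM$. Given a set $\cV\subset\cR$ of unit vectors, we say that real Rel is \emph{polynomially mixing along $\cV$} if there are $C,\delta>0$ such that \eqref{eq:mix} holds on $\cM$ for all positive multiples of vectors in $\cV$.

\begin{thm}\label{thm:general}
Let $\cM$ be an orbit closure, and let $\cV\subset\cR$ be a compact set of unit vectors, none of which is isotrivial. Then real Rel is polynomially mixing along $\cV$.
\end{thm}

For two classes of orbit closures we obtain a complete dichotomy.

\begin{thm}\label{thm:dichotomy}
Suppose that $\cM$ is defined over $\Q$, or has complex dimension $3$. For a unit vector $v\in\cR$, the following are equivalent.
\begin{enumerate}
\item The flow $\Rel_{tv}$ has a dense orbit in $\cM$.
\item The flow $\Rel_{tv}$ is ergodic.
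\item Real Rel is polynomially mixing along $\{v\}$.
\end{enumerate}
If $\cM$ is defined over $\Q$, these hold exactly when $v$ is not isotrivial.
\end{thm}

For instance, by \cite[Theorem 5.2]{Win1}, the real Rel flow is polynomially mixing on each eigenform locus of non-square discriminant in $\wt\Omega_1\cM_2(1,1)$.

We leave two questions open. Our exponents come from a compactness argument and are not explicit. Also, we do not decide whether (1) implies (3) when $v$ is isotrivial and $\cM$ is an orbit closure of complex dimension at least $4$ that is not defined over $\Q$.

\medskip\noindent\textbf{Real Rel and the Hodge norm.}
The proof has three parts. In Section \ref{sec:almost}, we alternate the geodesic flow with a small diffusion along real Rel orbits. If the resulting operator damps Lipschitz functions of mean zero exponentially fast, then real Rel is polynomially mixing. Otherwise, its normalized iterates give rapidly oscillating functions whose mass equidistributes and which are almost invariant under both real and imaginary Rel.

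In Section \ref{sec:defect}, we record the directions in which these functions oscillate. The usual microlocal defect measure is not enough, because it may sit on the covector dual to the horocycle direction, which is Rel invariant. We therefore magnify a parabolic neighborhood of that covector. The result is a Rel invariant measure on a projective bundle of covectors transverse to the $\SL(2,\R)$-orbits. In Section \ref{sec:hodge}, we use subharmonicity of the Hodge norm to show that such a measure forces $v$ to be isotrivial.

\medskip\noindent\textbf{Notes and references.}
The closest earlier work is \cite{CW}, which also characterizes the ergodic real Rel flows on all orbit closures, subject to the measure classification mentioned above. By the general argument in \cite[Section 3.3]{CW}, an ergodic real Rel flow is mixing of all orders, so this applies to all the mixing flows above. The exceptional orbits in Corollary \ref{cor:dim} can be complicated. Hooper and Weiss \cite{HW} found a divergent orbit, and Ospina \cite{Osp} found orbit closures with no affine structure. For ergodicity and dense leaves of the full absolute period foliation, see \cite{McM,CDF,Ham,Win2,Ygo}.

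Several ideas in the proof come from other settings. Passing from ergodic averages to mixing by shearing goes back to Marcus \cite{Mar}. Section \ref{sec:defect} adapts the defect measures of G\'erard \cite{Ger} and Tartar, and their two-microlocal refinements \cite{FK}. DeWitt and Dolgopyat \cite{DD} derive spectral gaps for random conservative dynamics from the action on covectors. The use of subharmonicity of Hodge norms is due to Kontsevich and Forni \cite{For}, who worked along Teichm\"uller disks.

\section{Background}\label{sec:background}

We fix notation, state the results we rely on, and derive three estimates for the action of $G=\SL(2,\R)$. Functions are real-valued outside Section \ref{sec:defect}, and $\|\cdot\|_2$ is the norm of $L^2(\mu)$.

\medskip\noindent\textbf{Orbit closures.}
By \cite{EM,EMM}, $\cM$ is the area-$1$ locus of a properly immersed linear suborbifold, and $\mu$ is obtained from Lebesgue measure by the cone construction. We replace $\cM$ by a connected finite cover of its normalization that is a manifold. The results quoted below hold on this cover, and our conclusions descend from it.

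In period coordinates, a point of $\cM$ is $x=a+ib$ with $a,b\in T$ and $\ip{a,b}=1$. Here $\ip{\cdot,\cdot}$ is the intersection form, pulled back by $p$. It is nondegenerate on $p(T)$ \cite{AEM}, and $T$ is defined over a real number field \cite{Wri}. Write
\[
g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad
u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad
\bar u_s=\begin{pmatrix}1&0\\s&1\end{pmatrix}.
\]
The flow $g_t$ is mixing. The flows $u_s$ and $\bar u_s$ are generated by the vector fields $U=b$ and $\bar U=ia$. Define $G$-invariant bundles
\[
E_x=\{w\in T:\ip{w,a}=\ip{w,b}=0\},\qquad H=p(E)=E/\cR .
\]
The \emph{unstable space} at $x$ is $\{w\in T:\ip{w,b}=0\}=\R U\oplus E_x$. The \emph{stable space} is $\R\bar U\oplus iE_x$. We write $d^sF$ for the restriction of $dF$ to the stable space, and we regard $H^*$ as the annihilator of $\cR$ in $E^*$.

\begin{thm}[Eskin--Filip--Wright]\label{thm:EFW}
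Every nonzero $G$-invariant measurable subbundle of $E^*$ contains $H^*$.
\end{thm}

Indeed, by \cite[Theorem 1.2]{EFW}, the algebraic hull contains all automorphisms of $E_x$ that fix $\cR$ pointwise and are symplectic on $H_x$. A proper subspace of $E_x$ invariant under this group lies in $\cR$.

\medskip\noindent\textbf{Rel and the Finsler metric.}
For $v\in\cR$ and $z\in\C$, the map $\Rel_{zv}$ is translation by $zv$ in period coordinates. It preserves $\mu$ where it is defined. The bundles $E$ and $H$, and the stable and unstable spaces, are parallel along it. Let $X_v=v$ and $Y_v=iv$ be the corresponding commuting vector fields. We call their integral surfaces \emph{$v$-leaves}. Real Rel flows are complete on the conull set of forms without horizontal saddle connections \cite{BSW}, and
\[
g_t\Rel_v=\Rel_{e^tv}g_t .
\]

The Finsler norm of \cite{AGY} is $\|w\|_x=\sup_\gamma|w(\gamma)|/|x(\gamma)|$, where $\gamma$ runs over saddle connections. It follows from the definition that $\|Dg_t\|\le e^{2|t|}$, and that $\bar U$ and the generator of $g_t$ have norm at most $1$. Also, for $t\geq0$, $Dg_t$ does not expand stable vectors and $Dg_{-t}$ does not expand unstable vectors.

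Let $\sys(x)$ be the length of a shortest saddle connection. The sets $\{\sys\ge\eps\}$ are compact, and the Siegel--Veech formula \cite{EMa} gives
\begin{equation}\label{eq:thin}
\mu\{\sys<\eps\}\le C\eps^2 .
\end{equation}
The function $\log\sys$ is $1$-Lipschitz, and so is $\log\|w\|_x$ for a locally constant vector $w$ \cite[Section 5]{AG}. Along the path $\Rel_{tzv}x$, the systole changes at rate at most $|z||v|$, and the Finsler speed is at most $|z||v|/\sys$. Integrating, we get
\begin{equation}\label{eq:short}
|z||v|\le\tfrac12\sys(x)\quad\Longrightarrow\quad \Rel_{zv}x\text{ is defined and }\|D\Rel_{zv}(x)\|\le2 .
\end{equation}

\medskip\noindent\textbf{Recurrence.}
We use two known facts. First, for each compact set $K_0$ there is $t_0$ such that a geodesic segment that begins and ends in $K_0$, and spends time at least $t_0$ there, contracts stable vectors by a factor of $2$. See \cite[Section 4]{AG}, which builds on \cite{For}.

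Second, there is a proper, locally bounded, rotation invariant function $V:\cM\to[1,\infty)$ that changes by bounded factors under bounded subsets of $G$ and has the following property. For some $C$, every $\eps>0$, and all sufficiently large $t$, the average of $V(g_tkx)$ over $k\in\mathrm{SO}(2)$ is at most $\eps V(x)+C$. See \cite{EMa,Ath} or \cite[Proposition 2.13]{EMM}. This inequality implies $V\in L^1(\mu)$ \cite[Section 3]{EMM}.

For an integer $k\ge0$, let $\Theta_k(x)\le1$ be the norm of $Dg_k$ on the stable space at $g_{-k}x$.

\begin{lem}\label{lem:rec}
There are a compact set $K_1$ and $c>0$ with the following property. Let $J_k$ be the indicator function of $\{x:g_{-i}x\notin K_1\text{ for }i=1,\dots,k\}$, and let $\Xi_k=\Theta_k^2+J_k$. Then $\int\Xi_k\,d\mu\le Ce^{-ck}$. Moreover, for every compact $K$ and locally Lipschitz $F$,
\[
\int_K F^2\,\Xi_k\,d\mu\le C_Ke^{-ck}\big(\|F\|_2^2+\|\bar UF\|_2^2\big).
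\]
\end{lem}

\begin{proof}
We first show, by the large deviation argument of \cite{Ath}, that
\begin{equation}\label{eq:arc}
\int_0^1\Xi_k(\bar u_sx)\,ds\le CV(x)e^{-ck}.
\end{equation}
Write $\bar u_s$ as an upper triangular matrix times a rotation. This shows that $\int_0^1V(g_{-t}\bar u_sx)\,ds$ is at most a fixed multiple of the circle average above. Take $\tau$ large with $Q=e^{2\tau}$ an integer. For $s$ uniform in $[0,1]$, put $x_l=g_{-l\tau}\bar u_{\lfloor Q^ls\rfloor/Q^l}x$. Then $x_{l+1}=g_{-\tau}\bar u_{i/Q}x_l$, where $i$ is the next digit of $s$ in base $Q$. So $(x_l)$ is a Markov chain, and
\[
\mathbb E[V(x_{l+1})\mid x_l]\le V(x_l)/8+C_1 .
\]
The right side is at most $V(x_l)/4$ when $V(x_l)>8C_1$, and is always at most $(1+C_1)V(x_l)$. Let $N_l$ count the $i<l$ with $V(x_i)\le8C_1$. Then $V(x_l)4^{l-N_l}(1+C_1)^{-N_l}$ is a supermartingale. Hence, for small $c_1>0$, the probability that $N_l\le c_1l$ is at most $2^{-l}V(x)$.

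Let $K_0$ be the closure of $g_{[-\tau,0]}\bar u_{[0,1]}\{V\le8C_1\}$, and let $K_1=g_{[-1,1]}K_0$. Outside a set of $s$ of measure $CV(x)2^{-k/\tau}$, the segment $g_{[-k,0]}\bar u_sx$ spends a definite proportion of its time in $K_0$. For those $s$, $J_k(\bar u_sx)=0$ and $\Theta_k(\bar u_sx)$ is exponentially small. This proves \eqref{eq:arc}, and integrating in $x$ gives the first claim.

By invariance of $\mu$, the integral in the second claim is at most
\[
\int_{\bar u_{[-1,0]}K}\ \sup_{0\le s\le1}F(\bar u_sx)^2\int_0^1\Xi_k(\bar u_sx)\,ds\,d\mu(x).
\]
The supremum is at most $2\int_0^1(F^2+(\bar UF)^2)(\bar u_sx)\,ds$. Now apply \eqref{eq:arc}.
\end{proof}

\noindent\textbf{Consequences of mixing.}
The next lemma is a form of Margulis' thickening argument.

\begin{lem}\label{lem:equi}
Consider a tight family of locally Lipschitz probability densities $F$ on $(\cM,\mu)$ for which $\int\|d^sF\|\,d\mu$ is bounded. For $\varphi\in C_c^\infty(\cM)$, we have $\int F\cdot(\varphi\circ g_{-k})\,d\mu\to\int\varphi\,d\mu$ as $k\to\infty$, uniformly over the family.
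\end{lem}

\begin{proof}
Put $\varphi_k=\varphi\circ g_{-k}-\int\varphi\,d\mu$. By tightness, it suffices to show that $\int\psi F\varphi_k\,d\mu\to0$ uniformly, for a smooth $\psi$ supported in a chart with coordinates $(a,[b])\in T\times\bP(T)$. Mollify the density of $\psi F\mu$ at scale $\eps$ in the stable variable $[b]$. This changes it by $O(\eps)$ in $L^1$. Next mollify in $a$. This changes the integral by $O(\eps)$, because the $a$-directions are spanned by the unstable and flow directions, in which the $\varphi_k$ are uniformly Lipschitz. For fixed $\eps$, the mollified densities form a precompact subset of $L^2$, and $\varphi_k\to0$ weakly.
\end{proof}

Let $P_LF=\frac1L\int_0^LF\circ u_s\,ds$, and define $\bar P_L$ in the same way using $\bar u_s$. Let $\pi$ be the representation of $G$ on the space $L^2_0$ of functions of mean zero.

\begin{lem}\label{lem:angle}
For each $\eps>0$, the norm of $P_\eps\bar P_L$ on $L^2_0$ tends to $0$ as $L\to\infty$.
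\end{lem}

\begin{proof}
By \cite{AG}, $\pi$ has a spectral gap, so some tensor power of $\pi$ is tempered. The spectral transfer principle \cite{Nev} and the Kunze--Stein inequality \cite{KS} then give $C,c>0$ such that $\|\pi(\phi)\|\le C\|\phi\|_{L^{3/2}(G)}^c$ for all probability densities $\phi$ on $G$.

Conjugation by $g_t$ shows that $\|P_L\bar P_{L'}\|$ depends only on $LL'$, so it suffices to treat $P_L\bar P_L$. In the coordinates $u_r\bar u_su_t$, Haar measure is $|s|\,dr\,ds\,dt$. Thus $P_L\bar P_L\bar P_L^*P_L^*=\pi(\phi)$, where $\phi\le L^{-3}|s|^{-1}$ is supported in $[-L,L]^3$. Finally, $\int\phi^{3/2}=O(L^{-2})$.
\end{proof}

\section{Almost invariant functions}\label{sec:almost}

In this section, we identify the obstruction to polynomial mixing. The orbit closure $\cM$ is arbitrary.

\begin{thm}\label{thm:almost}
Let $\cV\subset\cR$ be a compact set of unit vectors along which real Rel is not polynomially mixing. Then there are $v_j\to v$ in $\cV$ and unit vectors $\Phi_j\in L^2_0$ with the following properties.
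\begin{enumerate}
\item The measures $\Phi_j^2\mu$ converge weakly to $\mu$.
\item For every $\eps>0$, we have $\|P_\eps\Phi_j\|_2\to0$.
\item For every compact $K$ and every $z\in\R\cup i\R$ with $|z|\le\frac12\min_K\sys$, we have $\|\Phi_j\circ\Rel_{zv_j}-\Phi_j\|_{L^2(K)}\to0$.
\end{enumerate}
\end{thm}

We call $(\Phi_j)$ an \emph{almost invariant sequence} for $v$.

\medskip\noindent\textbf{A damped geodesic flow.}
For a unit vector $v\in\cR$, write $r_s=\Rel_{sv}$. All constants in this section are independent of $v$. Fix $\chi\in C_c^\infty(\cM)$ with values in $[0,1]$ and equal to $1$ on a nonempty open set. Choose $0<\rho\le1/4$ and a nonempty open set $O$ such that $\sys\ge4\rho$ on $\supp\chi$, and such that $\chi\circ r_s=1$ on $O$ for all $|s|\le\rho$ and all $v$. Put $\chi_s=\chi\cdot(\chi\circ r_s)$ and
\[
BF=F+\int_{-\rho}^{\rho}\chi_s^2\,(F\circ r_s-F)\,ds .
\]
Since $\chi_{-s}\circ r_s=\chi_s$, this is a self-adjoint Markov operator, and
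\[
D(F):=\int F\cdot(F-BF)\,d\mu=\frac12\int_{-\rho}^\rho\|\chi_s(F\circ r_s-F)\|_2^2\,ds\le\|F\|_2^2 .
\]
Hence $0\le B\le1$, which gives
\begin{equation}\label{eq:energy}
\|F-BF\|_2^2\le D(F)\le\|F\|_2^2-\|BF\|_2^2 .
\end{equation}
Comparing both $F$ and $F\circ r_s$ with $F\circ r_t$, and averaging over $|t|\le\rho/2$, we also get
\begin{equation}\label{eq:onO}
\|F\circ r_s-F\|_{L^2(O)}^2\le CD(F)\qquad(|s|\le\rho/2).
\end{equation}

Call $f$ \emph{normalized} if $\int f\,d\mu=0$, $\|f\|_{\Lip}\le1$ and $\|Y_vf\|_2\le1$. For such $f$, define
\[
F_0=f,\qquad G_m=F_m\circ g_1,\qquad F_{m+1}=BG_m,
\]
and put $\alpha_m=\|F_m\|_2^2$ and $d_m=\alpha_m-\alpha_{m+1}$. Each $F_m$ is locally Lipschitz, has mean zero, and satisfies $|F_m|\le1$. By \eqref{eq:energy},
\begin{equation}\label{eq:loss}
\|F_{m+1}-G_m\|_2^2\le D(G_m)\le d_m .
\end{equation}

\begin{lem}\label{lem:decay}
Suppose there is $j\geq1$ such that $\alpha_m\le je^{-m/j}$ for all $m$, all $v\in\cV$, and all normalized $f$. Then real Rel is polynomially mixing along $\cV$.
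\end{lem}

\begin{proof}
Let $A_Lf=\frac1L\int_0^Lf\circ r_s\,ds$ for $L\geq1$. We can write
\[
F_{m+1}-G_m=\int_0^\rho(\phi_s-\phi_s\circ r_{-s})\,ds,\qquad\phi_s=\chi_s^2(G_m\circ r_s-G_m).
\]
After composing with $g_{-m-1}$, the integrand has the form $\phi-\phi\circ r_t$ with $|\phi|\le2$ and $|t|\le e^{m+1}$. Therefore
\[
\|A_L(F_{m+1}\circ g_{-m-1}-F_m\circ g_{-m})\|_2\le Ce^m/L .
\]
Summing gives $\|A_Lf\|_2\le\alpha_m^{1/2}+Ce^m/L$. Taking $m=\lfloor\frac12\log L\rfloor$, we obtain $\|A_Lf\|_2\le CL^{-4\delta}$ for normalized $f$, where $\delta=1/(16j)$.

Now assume only that $f$ has mean zero and $\|f\|_{\Lip}\le1$. Multiply $f$ by the cutoff $\min(1,\log^+(\sys/\eps))$ and subtract the mean. By \eqref{eq:thin}, this changes $f$ by $O(\eps)$ in $L^2$. The result is $O(\eps^{-1})$ times a normalized function. Taking $\eps=L^{-2\delta}$ gives $\|A_Lf\|_2\le CL^{-2\delta}$.

Finally, let $\|f'\|_{\Lip}\le1$ and $I(t)=\int(f\circ r_t)f'\,d\mu$. Since $r_{e^st}=g_sr_tg_{-s}$, we have $|I(e^st)-I(t)|\le2|s|$. For $t\ge1$, averaging $I$ over $[t,t+\sqrt t]$ yields
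\[
|I(t)|\le\|A_{\sqrt t}f\|_2+2t^{-1/2}\le Ct^{-\delta}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:almost}]
By Lemma \ref{lem:decay}, for each integer $j$ there are $v_j\in\cV$, a normalized $f$, and a least $N$ such that $\alpha_N>je^{-N/j}$. We pass to a subsequence with $v_j\to v$, and we omit $j$ from the notation for $f,N,r_s,B,D,F_m$. Put $\alpha=\alpha_N$. Then $N>j\log j$, and
\begin{equation}\label{eq:record}
1\le j^{-1}e^{N/j}\alpha,\qquad \alpha\le\alpha_m\le e^{(N-m)/j}\alpha\quad(0\le m\le N).
\end{equation}
In particular, $d_m\le(e^{(N-m)/j}-1)\alpha$ for $m<N$. Call $m$ \emph{late} if $N-2\sqrt j\le m<N$. Uniformly over late $m$, we have $\alpha_m/\alpha\to1$ and $d_m/\alpha\to0$ as $j\to\infty$. We will show that
\[
\Phi_j=F_M/\|F_M\|_2,\qquad M=N-\lfloor\sqrt j\rfloor,
\]
has the required properties. Assume that $1/j<c/2$, where $c$ comes from Lemma \ref{lem:rec}.

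\medskip\noindent\textbf{Step 1: Two uniformly contracted directions.}
Put
\[
h_m=\int_{-\rho}^\rho\chi_s\,|G_m\circ r_s-G_m|\,ds,\qquad S_m=\|Y_{v_j}F_m\|_2+\|\bar UF_m\|_2 .
\]
Then $h_m$ is supported in $\supp\chi$, and $\|h_m\|_2^2\le D(G_m)\le d_m$. When we differentiate $BG_m$, the terms in which the derivative falls on $\chi_s^2$ add up to a covector of norm at most $Ch_m$. For the other terms, write $Y=Y_{v_j}$ and use
\begin{gather*}
YG_m=e^{-1}(YF_m)\circ g_1,\qquad \bar UG_m=e^{-2}(\bar UF_m)\circ g_1,\\
Y(F\circ r_s)=(YF)\circ r_s,\qquad \bar U(F\circ r_s)=(\bar UF-sYF)\circ r_s .
\end{gather*}
Since $(1+\rho^2)e^{-1}<1/2$, we get $S_{m+1}\le S_m/2+Cd_m^{1/2}$. Thus
\[
S_m\le2^{1-m}+C\sum_{i=1}^m2^{-i}d_{m-i}^{1/2}.
\]
By \eqref{eq:record}, $4^{-m}\le j^{-1}e^{(N-m)/j}\alpha$. Together with the bound on $d_{m-i}$ and dominated convergence, this gives
\begin{equation}\label{eq:S}
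S_m^2\le Ce^{(N-m)/j}\alpha\quad(m\le N),\qquad S_m^2=o(\alpha)\quad(m\text{ late}).
\end{equation}
The same identities give $\|\bar Uh_m\|_2\le C(\alpha_m^{1/2}+S_m)$, so
\begin{equation}\label{eq:h}
\|h_m\|_2^2+\|\bar Uh_m\|_2^2\le Ce^{(N-m)/j}\alpha\qquad(m<N).
\end{equation}

By \eqref{eq:S}, $Y_{v_j}\Phi_j$ and $\bar U\Phi_j$ tend to $0$ in $L^2$. The first fact proves (3) for imaginary $z$. The second gives $\bar P_L\Phi_j-\Phi_j\to0$ for each $L$, and Lemma \ref{lem:angle} then proves (2).

\medskip\noindent\textbf{Step 2: The whole stable space.}
We claim that $\|d^sF_m\|_2^2\le C\alpha$ for late $m$.

The operator $\cL F=B(F\circ g_1)$ is a contraction of $L^2$. It is the transition operator of a Markov chain $x_{k+1}=g_1r_{s_k}x_k$, in which $|s_k|\le\rho$, and $s_k=0$ unless $x_k\in\supp\chi$. Fix a trajectory starting at $x$, and put $\sigma=\sum_{i<k}e^{-i}s_i$. If $i$ is the first index with $s_i\ne0$, then $g_ix\in\supp\chi$. Hence $\sys(x)\ge4\rho e^{-i}\ge2|\sigma|$. Near $x$ we have
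\[
g_1r_{s_{k-1}}\cdots g_1r_{s_0}=g_kr_\sigma ,
\]
since this holds on a dense set and both sides are continuous. By \eqref{eq:short}, the derivative of this map on the stable space at $x$ has norm at most $2\Theta_k(x_k)$.

Now differentiate $F_m=\cL F_{m-1}$ as in Step 1, and iterate. We find, almost everywhere,
\[
\|d^sF_m\|\le2\cL^m\Theta_m+C\sum_{k=0}^{m-1}\cL^k(\Theta_kh_{m-1-k}).
\]
For late $m$, Lemma \ref{lem:rec} together with \eqref{eq:record} and \eqref{eq:h} gives
\[
\|\Theta_m\|_2^2\le Ce^{-cm}e^{N/j}\alpha\le C\alpha,\qquad
\|\Theta_kh_{m-1-k}\|_2^2\le Ce^{-ck/2}\alpha .
\]
The claim follows by summing over $k$.

\medskip\noindent\textbf{Step 3: Equidistribution of mass.}
Let $K=K_1\cup\supp\chi$. For $k\ge0$, let $\Omega_k$ be the set of $x$ for which $k$ is the first nonnegative integer with $g_kx\in K$. These sets are precompact and partition $\cM$ up to a null set. For $k\geq 1$, we have $g_k\Omega_k\subset K\cap\{J_k=1\}$.

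Let $m$ be late. If $1\le k\le m$, then $F_m=F_{m-k}\circ g_k$ on $\Omega_k$. So Lemma \ref{lem:rec}, \eqref{eq:record} and \eqref{eq:S} give
\[
\int_{\Omega_k}F_m^2\,d\mu\le Ce^{-ck}(\alpha_{m-k}+S_{m-k}^2)\le Ce^{-ck/2}\alpha .
\]
If $k>m$, the same bound follows from $|F_m|\le1$ and $\mu(\Omega_k)\le Ce^{-ck}\le Ce^{-ck}e^{N/j}\alpha$.

Thus the densities $F_m^2/\alpha_m$, over all large $j$ and late $m$, form a tight family. By Step 2 and the Cauchy--Schwarz inequality, Lemma \ref{lem:equi} applies to this family. For fixed $k$ and $\varphi\in C_c^\infty(\cM)$, \eqref{eq:loss} gives
\[
\int\varphi\,\Phi_j^2\,d\mu=\int(\varphi\circ g_{-k})\,\frac{F_{M-k}^2}{\alpha_{M-k}}\,d\mu+o(1).
\]
Letting $j\to\infty$ and then $k\to\infty$ proves (1).

\medskip\noindent\textbf{Step 4: Real Rel.}
Fix $k\ge1$. By \eqref{eq:loss}, $\Phi_j\circ g_k-G_{M+k-1}/\|F_M\|_2\to0$ in $L^2$, and so $D(\Phi_j\circ g_k)\to0$. By \eqref{eq:onO},
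\[
\|\Phi_j\circ r_s-\Phi_j\|_{L^2(g_kO)}\to0\qquad(|s|\le e^k\rho/2).
\]
Now let $K$ and $z\in\R$ be as in (3). By ergodicity of $g_1$, finitely many sets $g_kO$ with $e^k\rho/2\ge|z|$ cover all of $K$ except a compact set $K'$ of arbitrarily small measure. By (1), the integrals of $\Phi_j^2$ over $K'$ and over $\Rel_{zv_j}K'$ both have upper limit at most $\mu(K')$. This proves (3) for real $z$.
\end{proof}

\section{Invariant measures on projective bundles}\label{sec:defect}

In this section, we turn an almost invariant sequence into an invariant measure. Lift $X_v$ and $Y_v$ to $E^*$ by parallel transport. A \emph{$v$-measure} is a nonzero positive measure on $\bP(E^*)$ that is invariant under the local flows of $X_v$ and $Y_v$, and whose projection to $\cM$ is at most a constant times $\mu$.

\begin{thm}\label{thm:defect}
If $H\ne0$ and there is an almost invariant sequence for $v$, then there is a $v$-measure.
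\end{thm}

Fix the sequence $(\Phi_j)$. Below, $\lim$ is the limit in $j$ along a fixed nonprincipal ultrafilter, and $(\cdot,\cdot)$ is the inner product of $L^2(\mu)$.

\medskip\noindent\textbf{Coordinates on unstable leaves.}
Let $\dim H=2q$ and $\dim E=l$. For $b$ in a small open set, choose smoothly a class $a(b)$ with $\ip{a(b),b}=1$ and a basis $e_1,\dots,e_l$ of $E_{a(b)+ib}$. We require that $e_1,\dots,e_{2q}$ project to a symplectic basis of $H$, and that the remaining vectors form a fixed basis of $\cR$. Writing
\[
a=a(b)+y_0b+y_1e_1+\dots+y_le_l
\]
gives coordinates $(y,b)$ on $\cM$. We take our charts to be convex. The unstable leaves are the sets where $b$ is constant, and $y$ is an affine coordinate on them. The measure $\mu$ is the product of $dy$ and a smooth measure in $b$. We have $U=\partial_{y_0}$, and $E$ has the frame
\begin{equation}\label{eq:frame}
Z_i=e_i-\ip{a,e_i}b=\partial_{y_i}-\sum_{k=1}^{l}y_k\ip{e_k,e_i}\,\partial_{y_0}\qquad(1\le i\le l).
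\end{equation}

\medskip\noindent\textbf{Quantization.}
Let $\xi$ be the variable dual to $y$, and let $\ip\xi=(1+|\xi|^2)^{1/2}$. The \emph{scaled derivatives} of a function $\sigma(y,b,\xi)$ are
\[
\ip\xi^{(|\gamma|-|\beta|)/2}\,\partial_y^\beta\partial_\xi^\gamma\sigma .
\]
Let $\cS$ be the space of smooth $\sigma$ whose scaled derivatives of each order are bounded. This is the class $S^0_{1/2,1/2}$, with $b$ as a parameter. Let $\Op(\sigma)$ be the Weyl quantization in $y$. It is unchanged by affine changes of coordinates on the leaves.

The Calder\'on--Vaillancourt theorem \cite[Theorem 18.6.3]{Hor} gives $C_0,N_0$, depending only on $l$, such that the $L^2$ operator norm of $\Op(\sigma)$ is at most $C_0$ times the supremum of the scaled derivatives of orders $0,\dots,N_0$. Let $[\sigma]$ be the limit, as $\Lambda\to\infty$, of the same supremum taken over $|\xi|\ge\Lambda$. We call $\sigma$ \emph{negligible} if $[\sigma]=0$. Fix a smooth function $\beta_0:[0,\infty)\to[0,1]$ that has compact support and equals $1$ near $0$.

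\begin{lem}\label{lem:op}
Let $\sigma\in\cS$, and let $\psi,\psi'$ be smooth real functions compactly supported in the chart.
\begin{enumerate}
\item We have $|\lim(\Op(\sigma)\psi\Phi_j,\psi'\Phi_j)|\le C_0[\sigma]\,\|\psi\|_2\|\psi'\|_2$.
\item The operators $\psi\Op(\sigma)$ and $\Op(\sigma)\psi$ differ from $\Op(\psi\sigma)$ by operators with negligible symbols.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\sigma_\Lambda=\beta_0(|\xi|/\Lambda)\sigma$. The operator $\Op(\sigma_\Lambda)\partial_{y_0}$ is bounded, so $\Op(\sigma_\Lambda)\psi(1-P_\eps)$ has norm $O_\Lambda(\eps)$. By Theorem \ref{thm:almost}(2), $\Op(\sigma_\Lambda)\psi\Phi_j\to0$. The norm of $\Op(\sigma-\sigma_\Lambda)$ is at most $C_0[\sigma]+o(1)$ as $\Lambda\to\infty$. Also, $\|\psi\Phi_j\|_2\to\|\psi\|_2$ by Theorem \ref{thm:almost}(1), and likewise for $\psi'$. This proves (1).

Write $\psi=\int\hat\psi(\eta)e^{i\eta\cdot y}d\eta$. The two products in (2) have Weyl symbols
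\[
\int\hat\psi(\eta)e^{i\eta\cdot y}\sigma(y,b,\xi\mp\eta/2)\,d\eta .
\]
Since $\hat\psi$ decays rapidly, the mean value theorem shows that these differ from $\psi\sigma$ by symbols whose scaled derivatives are $O(\ip\xi^{-1/2})$.
\end{proof}

Suppose $\sigma\in\cS$ is supported over a compact subset of the chart, and $\psi=1$ near that subset. Put
\[
\cW(\sigma)=\lim(\Op(\sigma)\psi\Phi_j,\psi\Phi_j).
\]
By Lemma \ref{lem:op}, this does not depend on $\psi$. By affine invariance, it does not depend on the chart. Using a partition of unity, we extend $\cW$ to symbols on the dual of the unstable bundle that are supported over a compact subset of $\cM$.

\medskip\noindent\textbf{Rescaling the transverse frequency.}
Let $\cA$ be the space of smooth functions $\theta(x,\zeta)$ on $E^*$ that agree, outside a compact set, with $\theta_\infty(x,[\zeta])$ for some $\theta_\infty\in C_c^\infty(\bP(E^*))$. Call a smooth Euclidean norm $|\cdot|_x$ on the dual of the unstable bundle \emph{adapted} if $|\xi|_x=|\xi(U)|$ whenever $\xi|_E=0$. Given an adapted norm, set
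\[
\zeta(x,\xi)=\frac{\xi|_{E_x}}{(1+|\xi|_x^2)^{1/4}},\qquad
\wt\theta(x,\xi)=\theta(x,\zeta(x,\xi)),\qquad W(\theta)=\cW(\wt\theta).
\]
In the frame \eqref{eq:frame}, we have $|\partial_y^\beta\partial_\xi^\gamma\zeta|\le C\ip\xi^{1/2-|\gamma|}$. So all scaled derivatives of $\zeta$ of positive order are bounded, and $\wt\theta\in\cS$. A derivative falling on the first argument of $\theta$ comes with a factor $\ip\xi^{-1/2}$. Hence, in each chart,
\begin{equation}\label{eq:chain}
[\wt\theta]\le\sup|\theta|+C\max_{1\le|\gamma|\le N_0}\sup|\partial_\zeta^\gamma\theta| .
\end{equation}

\begin{lem}\label{lem:inv}
The functional $W$ does not depend on the adapted norm, and is invariant under the local flows of $X_v$ and $Y_v$.
\end{lem}

\begin{proof}
Changing the norm replaces $\zeta$ by $t\zeta$, where $t(x,\xi)$ is a classical symbol of order $0$, bounded above and below. The difference $\theta(x,t\zeta)-\theta(x,\zeta)$ vanishes unless $|\zeta|\le C$. In that region, both norms of $\xi$ equal $|\xi(U)|+O(\ip\xi^{1/2})$. So $t-1$ and its scaled derivatives are $O(\ip\xi^{-1/2})$ there, and the difference is negligible.

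Let $\theta$ be supported over a small set, let $z\in\R\cup i\R$ be small, and put $R_j=\Rel_{zv_j}$ and $R=\Rel_{zv}$. These maps preserve $\mu$ and are affine between unstable leaves, so
\[
(\Op(\wt\theta)\psi\Phi_j,\psi\Phi_j)=\big(\Op(R_j^*\wt\theta)\,((\psi\Phi_j)\circ R_j),\ (\psi\Phi_j)\circ R_j\big).
\]
They also preserve $E$, and they preserve $U$ modulo $E$. Thus they pull back adapted norms to adapted norms, and $R_j^*\wt\theta$ is the symbol attached to $R_j^*\theta$ and the pulled back norm. These data converge smoothly, so $R_j^*\wt\theta\to R^*\wt\theta$ in $\cS$. By Theorem \ref{thm:almost}(3), $(\psi\Phi_j)\circ R_j-(\psi\circ R)\Phi_j\to0$ in $L^2$. Hence $W(\theta)=\cW(R^*\wt\theta)=W(R^*\theta)$.
\end{proof}

For $\eta\in\cR^*$, let $E^*_{x,\eta}$ be the affine space of $\zeta\in E_x^*$ with $\zeta|_\cR=\eta$. It is parallel to $H_x^*$, so it carries a symplectic volume $d\zeta$, which is preserved by Rel. For $\theta_0\in C_c^\infty(E_x^*)$, put
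\[
\|\theta_0\|_*=\sup_\eta\|\theta_0\|_{L^2(E^*_{x,\eta})}.
\]
The functional $W$ need not be positive. The following bound takes the place of positivity.

\begin{lem}\label{lem:HS}
For $\theta\in C_c^\infty(E^*)$, we have $|W(\theta)|\le C\int\|\theta(x,\cdot)\|_*\,d\mu(x)$, where $C$ depends only on $q$.
\end{lem}

\begin{proof}
First suppose that $\theta=\psi(x)^2\theta_0(\zeta)$ in a chart, where $\theta_0$ is constant in the frame \eqref{eq:frame}. Put $\lambda=\xi(U)$ and
\[
\sigma=(1-\beta_0(|\lambda|))\,\theta_0\big(|\lambda|^{-1/2}\xi(Z_1),\dots,|\lambda|^{-1/2}\xi(Z_l)\big).
\]
This is defined for all $y\in\R^{l+1}$. Over compact subsets of the chart it differs from $\wt\theta_0$ by a negligible symbol, as in Lemma \ref{lem:inv}. The operator $\psi\Op(\sigma)\psi$ only involves the values of $\sigma$ over the convex hull of $\supp\psi$. So Lemma \ref{lem:op} gives $W(\theta)=\lim(\Op(\sigma)\psi\Phi_j,\psi\Phi_j)$.

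The symbol $\sigma$ does not depend on $y_0$ or on $y_{2q+1},\dots,y_l$. Take the Fourier transform in these variables. This fixes $\lambda\neq0$ and the last $l-2q$ arguments $\eta$ of $\theta_0$, and leaves a Weyl operator on $L^2(\R^{2q})$. Its symbol is a function of the $2q$ linear forms $|\lambda|^{-1/2}\xi(Z_i)$, $i\le2q$, on $T^*\R^{2q}$. By \eqref{eq:frame}, their Poisson brackets are $\pm2\ip{e_i,e_k}$.

After division by $\sqrt2$, these forms therefore extend to linear symplectic coordinates. By metaplectic invariance \cite[Theorem 18.5.9]{Hor}, the operator is unitarily equivalent to $A\otimes1$ on $L^2(\R^q)\otimes L^2(\R^q)$. Up to reordering the variables, the Weyl symbol of $A$ is $(1-\beta_0(|\lambda|))\theta_0(\sqrt2\,\cdot,\eta)$. The Hilbert--Schmidt norm of $A$ is a constant times the $L^2$ norm of its symbol. Thus $\|\Op(\sigma)\|\le C\|\theta_0\|_*$, and
\[
|W(\theta)|\le C\|\theta_0\|_*\int\psi^2\,d\mu .
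\]

For a general $\theta$ supported over a chart, take a fine partition of unity $\sum\psi_i^2=1$ and points $x_i\in\supp\psi_i$. As the mesh tends to $0$, the sum $\sum\psi_i(x)^2\theta(x_i,\zeta)$ converges to $\theta$ uniformly, together with its $\zeta$-derivatives. By \eqref{eq:chain} and Lemma \ref{lem:op}, its image under $W$ converges to $W(\theta)$. This proves the bound over a chart, and a partition of unity gives it in general.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:defect}]
There are two cases.

\medskip\noindent\textbf{Case 1: $W$ is nonzero on $C_c^\infty(E^*)$.}
The spaces $L^2(E^*_{x,\eta})$ form a Hilbert bundle over $\cM\times\cR^*$. By Lemma \ref{lem:HS}, $W$ extends to a bounded functional on its continuous sections vanishing at infinity. The Riesz representation theorem for Hilbert-valued measures gives
\[
W(\theta)=\int_{\cM\times\cR^*}\int_{E^*_{x,\eta}}\theta\,w_{x,\eta}\,d\zeta\;d\nu_0(x,\eta),\qquad\|w_{x,\eta}\|_{L^2}=1,
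\]
with $\nu_0$ a positive measure. By Lemma \ref{lem:HS}, the projection of $\nu_0$ to $\cM$ is at most $C\mu$. The pair $(\nu_0,w)$ is unique, so it is invariant by Lemma \ref{lem:inv}. Hence $|w_{x,\eta}|^2\,d\zeta\,d\nu_0$ is a nonzero invariant measure on $E^*$. Since $q>0$, it gives no mass to the zero section. Its image in $\bP(E^*)$ is a $v$-measure.

\medskip\noindent\textbf{Case 2: $W$ vanishes on $C_c^\infty(E^*)$.}
Then $W(\theta)$ depends only on $\theta_\infty$, so $W$ defines an invariant functional $W_\infty$ on $C_c^\infty(\bP(E^*))$. Given $h\in C_c^\infty(\bP(E^*))$ supported over a chart, put
\[
\theta_\Lambda=(1-\beta_0(|\zeta|/\Lambda))\,h(x,[\zeta]).
\]
Its $\zeta$-derivatives of positive order are $O(1/\Lambda)$. Apply Lemma \ref{lem:op} and \eqref{eq:chain} to $\theta_\Lambda$, and let $\Lambda\to\infty$. For every smooth real $\psi$ supported in the chart, we get
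\[
|W_\infty(\psi^2h)|\le C_0\sup|h|\int\psi^2\,d\mu .
\]
So $W_\infty$ is a measure, and its total variation projects to at most $C_0\mu$. It is nonzero, because $W(\varphi)=\int\varphi\,d\mu$ for $\varphi\in C_c^\infty(\cM)$. Its total variation is a $v$-measure.
\end{proof}

\section{Hodge norms along Rel leaves}\label{sec:hodge}

In this section, we show that $v$-measures exist only in isotrivial directions, and we prove Theorems \ref{thm:strata}, \ref{thm:general} and \ref{thm:dichotomy}.

\begin{thm}\label{thm:hodge}
If $H\ne0$ and there is a $v$-measure, then $v$ is isotrivial.
\end{thm}

Disintegrate a $v$-measure as $\nu=\int\nu_x\,d\mu(x)$. The measures $\nu_x$ have bounded mass, and each small Rel translation in $\C v$ carries them to one another almost everywhere. Let $\Sigma_\nu(x)\subset E_x^*$ be the span of the support of $\nu_x$.

\begin{lem}\label{lem:span}
If $H\ne0$ and there is a $v$-measure, then there is one with $\Sigma_\nu=H^*$ almost everywhere.
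\end{lem}

\begin{proof}
The group $G$ preserves the span of $X_v$ and $Y_v$, so it acts on $v$-measures. Given $\nu$, let $\nu'=\sum_i2^{-i}(\gamma_i)_*\nu$, where $\gamma_i$ runs over a countable dense subgroup of $G$. Then $\Sigma_{\nu'}$ is invariant under this subgroup. The action of $G$ on measurable families of subspaces is continuous for convergence in measure, so $\Sigma_{\nu'}$ is $G$-invariant. By ergodicity it has constant dimension $k>0$. By Theorem \ref{thm:EFW} it contains $H^*$. It therefore suffices to find a $v$-measure supported on $\bP(H^*)$, and to apply this construction to it.

If $\nu'$ gives positive mass to $\bP(H^*)$, we restrict it to that set. Otherwise, fix a norm on $\cR^*$, and lift $\nu'_x$ to a symmetric measure $\hat\nu_x$ on the covectors $\zeta$ with $|\zeta|_\cR|=1$. The measure $\int\hat\nu_x^{\otimes k}\,d\mu(x)$ is invariant. It gives positive mass to the set of tuples $(\zeta_1,\dots,\zeta_k)$ that form a basis of $\Sigma_{\nu'}(x)$.

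For such a tuple, the restrictions $\zeta_i|_\cR$ are linearly dependent, because $\Sigma_{\nu'}\supset H^*\ne0$. Choose a nontrivial relation $\sum c_i\zeta_i|_\cR=0$ as a Borel function of these restrictions. Then $\sum c_i\zeta_i$ is a nonzero element of $H^*_x$. Parallel transport is trivial on $\cR$, so the map $(\zeta_i)\mapsto[\sum c_i\zeta_i]$ commutes with it. The image measure is a $v$-measure on $\bP(H^*)$.
\end{proof}

Write $\nabla=(X_v,Y_v)$ and $\Delta=X_v^2+Y_v^2$. For a nonzero real absolute cohomology class $c$, transported in parallel along a $v$-leaf, let $\phi=\log\|c\|^2$. Here $\|c\|$ is the Hodge norm.

\begin{lem}\label{lem:sub}
We have $\Delta\phi\ge|\nabla\phi|^2$.
\end{lem}

\begin{proof}
Choose a real symplectic basis of homology in which $c$ has zero $A$-periods and has $B$-periods $(1,0,\dots,0)$. Let $\Pi$ be the imaginary part of the period matrix in this basis. Then $\|c\|^2=(\Pi^{-1})_{11}$, so
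\[
e^{-\phi}=\min\{w^t\Pi w:w\in\R^g,\ w_1=1\}.
\]
The period matrix is holomorphic along the leaf. Thus $e^{-\phi}$ is a minimum of harmonic functions, and $0\ge\Delta e^{-\phi}=e^{-\phi}(|\nabla\phi|^2-\Delta\phi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hodge}]
Take $\nu$ as in Lemma \ref{lem:span}, and identify $H^*$ with $H$ by the intersection form. Both $\nabla\phi$ and $\Delta\phi$ are smooth on $\bP(H)$. Define
\[
\psi_\eps=\min\left(1,\frac{\log^+(\sys/\eps^2)}{\log(1/\eps)}\right).
\]
This is a compactly supported Lipschitz function on $\cM$, and it tends to $1$ as $\eps\to0$. Since $|\nabla\sys|$ is bounded, \eqref{eq:thin} gives
\[
\int|\nabla\psi_\eps|^2\,d\nu\le\frac{C}{\log^2(1/\eps)}\int_{\eps^2\le\sys\le\eps}\sys^{-2}\,d\mu\le\frac{C}{\log(1/\eps)} .
\]
Invariance of $\nu$ lets us integrate by parts. Lipschitz cutoffs from $\cM$ are allowed here, since the projection of $\nu$ is absolutely continuous. By Lemma \ref{lem:sub},
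\[
\int\psi_\eps^2\Delta\phi\,d\nu=-2\int\psi_\eps\nabla\psi_\eps\cdot\nabla\phi\,d\nu
\le2\left(\int|\nabla\psi_\eps|^2\,d\nu\right)^{1/2}\left(\int\psi_\eps^2\Delta\phi\,d\nu\right)^{1/2}.
\]
Letting $\eps\to0$, we find that $\Delta\phi$ and $\nabla\phi$ vanish $\nu$-almost everywhere.

For each $x$, the map
\[
c\mapsto\Delta\|c\|^2=\|c\|^2(\Delta\phi+|\nabla\phi|^2)
\]
is a positive semidefinite quadratic form on $H_x$. For almost every $x$, it vanishes on the support of $\nu_x$, which spans $H_x$. So it is zero for almost every $x$, and by continuity for every $x$. Hence $\nabla\|c\|^2=0$ for all $c\in H$.

The classes $p(a),p(b)$ are constant along the leaves. At every point they are orthonormal, and orthogonal to $H$, for the Hodge inner product. So the Hodge norm is parallel on all of $p(T)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
If $H=0$, every $v\in\cR$ is isotrivial, by the preceding paragraph. So we may assume $H\ne0$. If polynomial mixing fails along $\cV$, then Theorems \ref{thm:almost}, \ref{thm:defect} and \ref{thm:hodge} give an isotrivial vector in $\cV$.
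\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:strata}]
Here $\cR=\R^n_0$, and $p(T)$ is all of absolute cohomology. If $v$ is isotrivial, the period matrix is locally constant along $v$-leaves. By Torelli's theorem, so is the marked Riemann surface. A holomorphic $1$-form on a fixed surface is determined by its absolute periods, so the relative periods are also locally constant. Thus $v=0$. Now apply Theorem \ref{thm:general} to the unit sphere of $\R^n_0$.
\end{proof}

In complex dimension $3$ we have $H=0$. There we replace Theorems \ref{thm:defect} and \ref{thm:hodge} by a local spectral gap.

\begin{thm}[{\cite[Theorem A]{BISG}}]\label{thm:BISG}
Let $\Gamma<G$ be a dense subgroup whose adjoint action has algebraic entries in some basis. Let $O\subset G$ be nonempty, open and precompact. There are $C>0$ and $\gamma_1,\dots,\gamma_k\in\Gamma$ such that each $\Psi\in L^2_{\rm loc}(G)$ is within $C\sum_i\|\Psi(\,\cdot\,\gamma_i)-\Psi\|_{L^2(O)}$ of a constant in $L^2(O)$.
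\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:dichotomy}]
Clearly (3) implies (2), and (2) implies (1) because $\mu$ has full support. Assume (1). In our finite cover, this gives finitely many $v$-leaves whose union is dense.

Suppose that $\cM$ is defined over $\Q$. Integral cycles then define a lattice in $p(T)^*$. Let $\ell(x)>0$ be the least dual Hodge norm of a nonzero lattice vector. The function $\ell$ is continuous. It is not constant, since it tends to $0$ along a geodesic ray that pinches the core curve of a cylinder. If $v$ were isotrivial, $\ell$ would be constant on $v$-leaves. It would then take finitely many values on the connected space $\cM$, a contradiction. So $v$ is not isotrivial, and this implies (3) by Theorem \ref{thm:general}.

Suppose now that $\dim T=3$, so that $\dim p(T)=2$ and $\cR=\R v$. Choose a $v$-leaf $L$ whose closure has nonempty interior, and let $\Gamma=\{\gamma\in G:\gamma L=L\}$. The map $G\times L\to\cM$, $(h,x)\mapsto hx$, is a local diffeomorphism, and $hx\in L$ if and only if $h\in\Gamma$. So the closure of $\Gamma$ has nonempty interior, and $\Gamma$ is dense in $G$.

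The plane $p(T)$ is defined over a real number field $\Bbbk$. Hence the group of absolute periods of $L$ lies in $A\Bbbk^2$ for some $A\in\GL(2,\R)$. This group spans $\R^2$ and is preserved by $\Gamma$, so $\Gamma\subset A\SL(2,\Bbbk)A^{-1}$. Thus Theorem \ref{thm:BISG} applies to $\Gamma$.

If (3) fails, Theorem \ref{thm:almost} gives an almost invariant sequence $\Phi_j$ with $v_j=v$. By property (3) of that theorem and dominated convergence, in each small foliation box the difference between $\Phi_j$ and its plaque averages tends to $0$ in $L^2$. Since $L$ is connected, chaining boxes gives functions $\Psi_j$ on $G$ such that
\[
\Phi_j(hx)-\Psi_j(h)\to0\quad\text{in }L^2_{\rm loc}(G\times L).
\]
For $\gamma\in\Gamma$, the substitution $(h,x)\mapsto(h\gamma,\gamma^{-1}x)$ shows that $\Psi_j(\,\cdot\,\gamma)-\Psi_j\to0$ in $L^2_{\rm loc}(G)$. By Theorem \ref{thm:BISG}, there are constants $c_j$ such that $\Phi_j-c_j\to0$ in $L^2$ of a nonempty open subset of $\cM$. Property (2) implies that $\Phi_j\to0$ weakly, so $c_j\to0$. This contradicts property (1).
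\end{proof}

\section{Exceptional orbits}\label{sec:dim}

In this section, we prove Corollary \ref{cor:dim}. The argument applies to any polynomially mixing real Rel flow on an orbit closure.

\begin{proof}[Proof of Corollary \ref{cor:dim}]
Let $d=\dim_\R\cM$. We may assume that $|v|=1$ and $\delta<1$. Fix a compact set $K$, a function $f\in C_c^\infty(\cM)$, and $\eps>0$. By \eqref{eq:mix}, the averages $A_Lf=\frac1L\int_0^Lf\circ\Rel_{sv}\,ds$ satisfy $\|A_Lf-\int f\,d\mu\|_2^2\le CL^{-\delta}$.

For large $L$, put $t=3\log L$ and $r=L^{-13}$. Call $x$ \emph{good} if $\sys(g_{-t}x)\ge L^{-3/2}$. The maps $g_{\pm t}$ are $L^6$-Lipschitz, so $\sys\circ g_{-t}$ varies by at most a factor of $2$ on a ball of radius $r$. If $x$ is good and $0\le s\le L$, then by \eqref{eq:short} the map
\begin{equation}\label{eq:distort}
\Rel_{sv}=g_t\Rel_{sL^{-3}v}g_{-t}
\end{equation}
is defined on the $r$-ball around $x$, with derivative of norm at most $2L^{12}$. So $A_Lf$ varies by $O(1/L)$ on this ball.

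Let $\mathcal B_L$ be the set of $x\in K$ that are not good or satisfy $|A_Lf(x)-\int f\,d\mu|>\eps$. By \eqref{eq:thin} and Chebyshev's inequality, the $r$-neighborhood of $\mathcal B_L$ has measure $O(L^{-\delta})$. Hence $\mathcal B_L$ is covered by $O(r^{-d+\delta/13})$ balls of radius $2r$. It follows that the points lying in infinitely many of the sets $\mathcal B_{(1+\eps)^k}$ form a set of Hausdorff dimension at most $d-\delta/13$. For every other $x\in K$, the forward orbit is defined for all time, and
\[
\limsup_{L\to\infty}\Big|A_Lf(x)-\int f\,d\mu\Big|\le\eps(1+2\sup|f|).
\]
Take the union of the exceptional sets over a compact exhaustion, a countable dense family of $f$, rational $\eps$, and the vectors $\pm v$. This proves the corollary with $\delta'=\delta/13$.
\end{proof}

The same distortion bound shows that \eqref{eq:mix} cannot be improved beyond a power law. Choose $r_0>0$ so that all balls of radius $r_0$ have measure at most $1/4$. For large $L$, choose a good point $x$ in a fixed compact set. Let $f_1$ and $f_2$ be the tent functions of height $1$ on the $r_0$-ball around $\Rel_{Lv}x$ and on the $r$-ball around $x$, respectively. By \eqref{eq:distort}, $f_1\circ\Rel_{Lv}\ge1/2$ on the support of $f_2$. The correlation at $Lv$ is therefore at least a constant times $L^{-13d}$, while $\|f_1\|_{\Lip}\|f_2\|_{\Lip}=O(L^{13})$. So any exponent in \eqref{eq:mix} satisfies $\delta\le13(d+1)$.

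\end{document}
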